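\documentclass[letterpaper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,fullpage,microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\eps{\varepsilon}

\title{A Linear Limit on Zero-Sum-Free Sequences\\ for All (Even Composite) Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Davenport constant $D(G)$, the least $k$ such that every sequence of $k$ elements of a finite abelian group $G$ has a nonempty subsequence with sum zero. A longstanding conjecture says that $D(C_m^n)=n(m-1)+1$. This is known when $m$ is a prime power. For general $m$ and $n$, even the order of magnitude has been open: the classical upper bound, from 1969, exceeds the conjectured value by a factor of about $\ln m$.

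We view a zero-sum-free sequence as a small independent tensor inside a group tensor of high order. We then give a partitioning tool for ruling out such sub-tensors, whose cost is only logarithmic in the number of parts.

Our main result is that $D(C_m^n)<3.21\,mn$ for all $m\ge2$ and $n\ge1$, so that $D(C_m^n)=\Theta(mn)$ with absolute constants. We also show that the conjecture is asymptotically correct, uniformly in $n$, for all moduli outside a very sparse set, and that it is asymptotically correct for every modulus when $n=o(\log m/\log\log m)$. We do not prove the exact formula.
\end{abstract}

\section{Introduction}

A basic problem in combinatorial number theory asks how many vectors with $n$ coordinates modulo $m$ are needed to guarantee that some of them add up to zero. A sequence in a finite abelian group $G$ is \emph{zero-sum-free} if no nonempty subsequence has sum $0$. The \emph{Davenport constant} $D(G)$ is one more than the greatest length of such a sequence. It controls factorization in number fields, $\{0,1\}$-solutions of congruences~\cite{BS80}, and subgraphs with prescribed degrees~\cite{AFK84}, and it appears in the proof that there are infinitely many Carmichael numbers~\cite{AGP94}. See~\cite{GG06} for a survey.

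Write $C_m$ for the cyclic group of order $m$. Repeating each standard basis vector $m-1$ times shows that
\begin{equation}\label{eq:lower}
D(C_m^n)\ \ge\ n(m-1)+1 .
\end{equation}
Equality has long been conjectured (see~\cite{AFK84,GG06,Gir18}). Olson~\cite{Ols69} proved it in 1969 when $m$ is a prime power, and also when $n\le2$. In the same year, van Emde Boas and Kruyswijk~\cite{EK69} proved a bound for every finite abelian group, which gives
\begin{equation}\label{eq:old}
D(C_m^n)\ \le\ m\bigl(1+(n-1)\ln m\bigr).
\end{equation}
Other proofs are due to Meshulam~\cite{Mes90} and to Alford, Granville and Pomerance~\cite{AGP94}. Much later, Girard~\cite{Gir18} showed that $D(C_m^n)=(1+o(1))mn$ when $n$ is fixed and $m\to\infty$.

Each of the known approaches meets an obstacle once $m$ has several prime factors and $n$ is large:
\begin{itemize}
\item Olson's argument needs the augmentation ideal of the group algebra to be nilpotent. This happens only for $p$-groups.
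\item The argument behind \eqref{eq:old} applies to every modulus, but it loses the factor $\ln m$.
\item Arguments by induction on subgroups lose factors that grow with $n$. Chintamani et al.~\cite{CMG12} obtain $n^{\nu}(m-1)+1$, where $\nu$ is the number of distinct primes dividing $m$. The error term in Girard's proof involves a constant of Alon and Dubiner~\cite{AD95}, which is at least exponential in $n$.
\item The slice rank bounds for multicolored sum-free sets~\cite{BCC17,LS19} handle composite $m$ by passing to one Sylow subgroup. They pay for its index, which is exponential in $n$.
\end{itemize}
To our knowledge, it was therefore open whether $D(C_m^n)/(mn)$ is bounded.

\paragraph{Our results.}
We show that it is. The \emph{rank} of a finite abelian group is the least size of a generating set. Our \textbf{main result} is:

\begin{theorem}\label{thm:main}
Every finite abelian group $G$ of exponent $m\ge2$ and rank $n$ satisfies $D(G)<3.21\,mn$. In particular,
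\[
n(m-1)+1\ \le\ D(C_m^n)\ <\ 3.21\,mn\qquad\text{for all } m\ge2,\ n\ge1 .
\]
\end{theorem}

\noindent\textbf{Hence the conjectured value of $D(C_m^n)$ is correct up to an absolute constant, whatever the rank and however the modulus factors.}

The constant can usually be taken close to $1$. We prove the following further results.
\begin{enumerate}
\item \textbf{Almost Every Modulus, in Every Rank.} If $q$ is the largest prime power dividing $m$, then
\[
D(C_m^n)\le mn\left(1+\sqrt{\ln(m/q)/q}\,\right)^2 .
\]
For each $\eps>0$, all but $X^{o(1)}$ of the moduli $m\le X$ therefore satisfy $D(C_m^n)\le(1+\eps)mn$ for all $n$ at once (Theorem~\ref{thm:almostall}).
\item \textbf{Every Modulus, in Growing Rank.} Girard's asymptotic formula holds whenever $m\to\infty$ and $n=o(\log m/\log\log m)$ (Theorem~\ref{thm:smallrank}).
\item \textbf{A Bound for Every Abelian Group.} If $G=P\oplus H$, where $P$ is a $p$-group and $p\nmid|H|$, then
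\[
D(G)-1\le \exp(H)\left(\sqrt{D(P)-1}+\sqrt{\ln|H|}\right)^2,
\]
where $\exp(H)$ is the exponent of $H$ (Theorem~\ref{thm:group}).
\end{enumerate}

We do not prove that equality holds in \eqref{eq:lower}. We also claim no improvement in very small rank, where special arguments can give better constants.

\section{Overview of Results and Proofs}

Our plan has a parallel in the work of Alman and Vassilevska Williams~\cite{AV18} on limits of matrix multiplication algorithms. To rule out a structure inside a tensor, they turn it into an independent sub-tensor. They then bound independent sub-tensors by partitioning the ambient tensor into parts which are each too weak to support one. Our argument has a similar shape, for tensors whose order grows with the group. The notation is defined in Section~\ref{sec:prelims}.

\paragraph{Step 1: From Zero-Sum-Free Sequences to Independent Tensors.}
In~\cite[Lemma 6.1]{AV18}, independent sub-tensors of the group tensor of order three are identified with tri-colored sum-free sets. In Section~\ref{sec:independent}, we observe that $D(G)$ is the largest order $k$ at which the group tensor $T_G^{(k)}$ has an independent sub-tensor with two terms. A zero-sum-free sequence also supplies many inputs on which the group tensor cannot vanish: each factor has a free nonzero parameter.

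\paragraph{Step 2: A Partitioning Tool for High Order.}
The partitioning bound of~\cite[Theorem 5.3]{AV18} has one summand for each part. We will have exponentially many parts, so a bound of that shape cannot rule out two terms. In Section~\ref{sec:partition}, we instead look for one input on which all the parts vanish. We assume that each part vanishes as soon as more than $d$ of its $k$ arguments lie in certain subspaces, and that a random argument does so with probability at least $1/r$. If there are $N$ parts, a good input exists once $k>r(\sqrt d+\sqrt{\ln N})^2$.

\paragraph{Step 3: Partitioning the Group Tensor.}
Let $m=qr$, where $q$ is a power of a prime $p$ that does not divide $r$. In Section~\ref{sec:groups}, we work in characteristic $p$ and split the group tensor of $C_m^n$ into $N=r^n$ parts, one for each character of $C_r^n$. Each part is a copy of the group tensor of $C_q^n$, and so has $d=n(q-1)$. We choose the free parameters from Step 1 to be random $r$th roots of unity.

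\paragraph{The Main Result.}
Steps 1--3 bound the length of a zero-sum-free sequence by
\[
rn\bigl(\sqrt q+\sqrt{\ln r}\bigr)^2 .
\]
Now take $q$ to be the \emph{largest} prime power dividing $m$. Then $m$ divides $\operatorname{lcm}(1,\dots,q)$, so $\ln r=O(q)$, and the bound is $O(rnq)=O(mn)$. The logarithm in \eqref{eq:old} is still present, but it is now added to $q$ rather than multiplied by it.

\paragraph{Where the Ingredients Come From.}
Our strategy resembles that of~\cite{AV18}, but uses none of its theorems. The algebraic ingredients are classical. Nilpotence of the augmentation ideal is Olson's argument~\cite{Ols69}. Twisting by roots of unity, so that every character annihilates some factor of a product, is the argument of~\cite{EK69} and~\cite{AGP94}. Gao and Geroldinger~\cite{GG09} study vanishing products of this kind over general rings. Working modulo one prime divisor of $|G|$ is also how~\cite{BCC17,Saw18} treat groups that are not $p$-groups. Our contribution is to run the two classical arguments together, covering every character many times, and to choose the prime so that the union bound costs only a constant factor. The reduction in Section~\ref{sec:smallrank} is the one used by Girard~\cite{Gir18}.

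\section{Preliminaries}\label{sec:prelims}

\subsection{Tensor Notation and Definitions}

Let $\F$ be a field, and let $X_1,\dots,X_k$ be disjoint finite sets of variables. A \emph{tensor of order $k$} is a multilinear form
\[
T=\sum_{x_1\in X_1,\dots,x_k\in X_k}T_{x_1\dots x_k}\,x_1\cdots x_k
\]
with coefficients in $\F$. Its \emph{terms} are the monomials with nonzero coefficient. Given vectors $\phi_l\in\F^{X_l}$, we write $T(\phi_1,\dots,\phi_k)$ for the value of the form.

A \emph{zeroing out} of $T$ is obtained by setting some variables to $0$. A tensor is \emph{independent} if no two of its terms share a variable. The \emph{independence number} $I(T)$ is the greatest number of terms in an independent zeroing out of $T$.

\subsection{Group Tensors}

All groups are finite and abelian, and are written additively. The group algebra $\F[G]$ has basis $\{z^g:g\in G\}$, with $z^gz^h=z^{g+h}$. We write $\tau_G(f)$ for the coefficient of $z^0=1$ in $f\in\F[G]$.

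\begin{definition}
The \emph{group tensor of $G$ of order $k$} is
\[
T_G^{(k)}=\sum_{g_1+\dots+g_k=0}x_{1,g_1}\cdots x_{k,g_k}.
\]
\end{definition}

We identify each of its $k$ arguments with an element of $\F[G]$, so that
\begin{equation}\label{eq:trace}
T_G^{(k)}(\phi_1,\dots,\phi_k)=\tau_G(\phi_1\cdots\phi_k).
\end{equation}
Independent zeroing outs of $T_G^{(k)}$ are the \emph{$k$-colored sum-free sets} of~\cite{LS19}. They do not depend on the field.

\subsection{Two Known Estimates}

We will use two published results. The second is needed only for Theorem~\ref{thm:smallrank}.

\begin{theorem}[{\cite[Theorem 12]{RS62}}]\label{thm:RS}
For every positive integer $y$, $\ln\operatorname{lcm}(1,\dots,y)<1.03883\,y$.
\end{theorem}

\begin{theorem}[\cite{AD95}]\label{thm:AD}
There are positive integers $A(n)$, with $\ln A(n)=O(n\ln(n+1))$, such that for all $s,n\ge1$, every sequence of at least $A(n)s$ elements of $C_s^n$ has a subsequence of length exactly $s$ with sum $0$.
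\end{theorem}

For $m\ge2$, let $q(m)$ be the largest prime power dividing $m$. It is coprime to $m/q(m)$. Since $m$ divides $\operatorname{lcm}(1,\dots,q(m))$, Theorem~\ref{thm:RS} gives
\begin{equation}\label{eq:bigq}
\ln m<1.03883\,q(m).
\end{equation}

\subsection{Why Slice Rank Does Not Suffice}

Suppose $m$ is not a prime power. Then for every field, some prime $\ell\mid m$ differs from the characteristic. The group tensor of $C_m^n$ zeroes out to that of $C_\ell^n$, which becomes a diagonal tensor of size $\ell^n$ after a change of basis over the algebraic closure. So its slice rank is at least $2^n$ for every order $k\ge2$, whereas we want to show that its independence number is $1$. Our argument uses more information: it evaluates the tensor only on vectors supported on the variables which survive the zeroing out.

\section{Zero-Sum-Free Sequences and Independent Tensors}\label{sec:independent}

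We begin by expressing the Davenport constant in terms of independence numbers.

\begin{lemma}\label{lem:independent}
For every $k\ge2$, we have $I(T_G^{(k)})\ge2$ if and only if $k\le D(G)$.
\end{lemma}

\begin{proof}
Suppose $k\le D(G)$. Take a zero-sum-free sequence $g_1,\dots,g_{k-1}$, and let $g_k=-(g_1+\dots+g_{k-1})$. No proper nonempty subset of $\{1,\dots,k\}$ indexes a zero sum, since otherwise it or its complement would be such a subset of $\{1,\dots,k-1\}$. In particular, every $g_l$ is nonzero. Keeping only the variables $x_{l,0}$ and $x_{l,g_l}$ leaves exactly two terms, and they share no variable.

Conversely, take two terms $\prod_l x_{l,a_l}$ and $\prod_l x_{l,b_l}$ of an independent zeroing out, and let $g_l=b_l-a_l$. Suppose $\sum_{l\in S}g_l=0$ for a nonempty $S\subseteq\{1,\dots,k-1\}$. Then $\prod_{l\in S}x_{l,b_l}\prod_{l\notin S}x_{l,a_l}$ is also a term of the zeroing out. It differs from the first term but shares $x_{k,a_k}$ with it, a contradiction. Hence $g_1,\dots,g_{k-1}$ is zero-sum-free, and $k\le D(G)$.
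\end{proof}

If we drop the last element $g_k$, the same zeroing out has just one term. The tensor then cannot vanish on an input which gives that term a nonzero value.

\begin{lemma}\label{lem:nonzero}
If $g_1,\dots,g_k$ is zero-sum-free in $G$, then for all nonzero $\zeta_1,\dots,\zeta_k\in\F$,
\[
T_G^{(k)}(z^{g_1}-\zeta_1,\ \dots,\ z^{g_k}-\zeta_k)\ne0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:trace}, the value is the sum of $\prod_{l\notin S}(-\zeta_l)$ over all $S\subseteq\{1,\dots,k\}$ with $\sum_{l\in S}g_l=0$. The only such set is $S=\emptyset$.
\end{proof}

\section{A Partitioning Tool for Tensors of High Order}\label{sec:partition}

We now say what it means for a part to be weak.

\begin{definition}
Let $T$ be a tensor over $X_1,\dots,X_k$, and let $W_l\subseteq\F^{X_l}$ be subspaces. We say that $T$ has \emph{depth at most $d$} with respect to $W_1,\dots,W_k$ if $T(\phi_1,\dots,\phi_k)=0$ whenever $\phi_l\in W_l$ for more than $d$ indices $l$.
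\end{definition}

\begin{example}\label{ex:lower}
Consider the tensor
\[
\sum_{\substack{i_1,\dots,i_k\ge0\\ i_1+\dots+i_k=q-1}}x_{1,i_1}\cdots x_{k,i_k}.
\]
For $k=3$, this is the lower triangular tensor $T_q^{lower}$ of~\cite[Section 7.3]{AV18}, with one set of variables listed in reverse. Let $W_l$ consist of the vectors which vanish at $x_{l,0}$. Each term has at most $q-1$ nonzero indices, so the depth is at most $q-1$, however large $k$ is.
\end{example}

The next theorem handles a sum of many tensors of small depth. Different parts may use different subspaces.

\begin{theorem}\label{thm:partition}
Let $T=T_1+\dots+T_N$ be a tensor of order $k$, where $T_j$ has depth at most $d$ with respect to $W_{j,1},\dots,W_{j,k}$. Let $r\ge1$, and let $\phi_1,\dots,\phi_k$ be independent random vectors, each with finitely many possible values, such that
\begin{itemize}
\item $\Pr[\phi_l\in W_{j,l}]\ge1/r$ for all $j$ and $l$, and
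\item $T(\phi_1,\dots,\phi_k)\ne0$ with probability $1$.
\end{itemize}
Then for every $t\in(0,1)$,
\begin{equation}\label{eq:tool}
k\ \le\ \frac{\ln N+d\ln(1/t)}{-\ln\bigl(1-(1-t)/r\bigr)}\ \le\ r\cdot\frac{\ln N+d\ln(1/t)}{1-t}.
\end{equation}
In particular, $k\le r\bigl(\sqrt d+\sqrt{\ln N}\bigr)^2$.
\end{theorem}

\begin{proof}
Let $B_j$ be the number of indices $l$ with $\phi_l\in W_{j,l}$. If $T(\phi_1,\dots,\phi_k)\ne0$, then some part $T_j$ is nonzero on this input, and so $B_j\le d$ for that $j$. Therefore, with probability $1$,
\[
t^d\le\sum_{j=1}^N t^{B_j}.
\]
Since the $\phi_l$ are independent,
\[
\E\bigl[t^{B_j}\bigr]=\prod_{l=1}^k\bigl(1-(1-t)\Pr[\phi_l\in W_{j,l}]\bigr)\le\left(1-\frac{1-t}{r}\right)^k .
\]
Hence $t^d\le N(1-(1-t)/r)^k$. Taking logarithms gives the first inequality in \eqref{eq:tool}, and $-\ln(1-u)\ge u$ gives the second.

For the last claim, let $t=e^{-s}$ with $s>0$. Then $1/(1-t)=1+1/(e^s-1)\le1+1/s$, so
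\[
k\le r(\ln N+ds)\left(1+\frac1s\right)=r\left(d+\ln N+ds+\frac{\ln N}{s}\right).
\]
The infimum of the right side over $s>0$ is $r(\sqrt d+\sqrt{\ln N})^2$.
\end{proof}

\section{Bounds for Group Tensors}\label{sec:groups}

Throughout this section, $p$ is a prime and $\F$ is the algebraic closure of $\F_p$. We write $G=P\oplus H$, where
\[
P=C_{q_1}\oplus\dots\oplus C_{q_n}
\]
with each $q_i$ a power of $p$, and $p\nmid|H|$. Let $d=\sum_i(q_i-1)$, and let $r$ be the exponent of $H$. Olson's theorem says that $d=D(P)-1$.

Let $J\subseteq\F[P]$ be the augmentation ideal, which is spanned by the elements $z^a-1$ for $a\in P$. We include the short proof of its nilpotence.

\begin{lemma}[\cite{Ols69}]\label{lem:nilpotent}
$J^{d+1}=0$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_n$ be the standard generators of $P$, and let $u_i=z^{e_i}-1$. In characteristic $p$, we have $u_i^{q_i}=z^{q_ie_i}-1=0$. For $a=\sum_i a_ie_i$ with $a_i\ge0$, the element $z^a-1=\prod_i(1+u_i)^{a_i}-1$ lies in the ideal generated by the $u_i$. So $J^{d+1}$ is generated by the monomials of degree $d+1$ in the $u_i$. Each of them is divisible by some $u_i^{q_i}$.
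\end{proof}

Since $p\nmid r$, the group $\mu_r$ of $r$th roots of unity in $\F$ has exactly $r$ elements. There are $|H|$ characters $\chi:H\to\mu_r$. Each one defines a homomorphism of algebras
\[
\pi_\chi:\F[G]\to\F[P],\qquad \pi_\chi(z^{(a,h)})=\chi(h)z^a .
\]
These give our partition.

\begin{lemma}\label{lem:split}
We have $T_G^{(k)}=\sum_\chi T_\chi$, where
\[
T_\chi(\phi_1,\dots,\phi_k)=\frac1{|H|}\,\tau_P\bigl(\pi_\chi(\phi_1)\cdots\pi_\chi(\phi_k)\bigr).
\]
Each $T_\chi$ has depth at most $d$ with respect to $W_\chi,\dots,W_\chi$, where $W_\chi=\pi_\chi^{-1}(J)$.
\end{lemma}

\begin{proof}
The sum $\sum_\chi\chi(h)$ equals $|H|$ if $h=0$, and equals $0$ otherwise. Since $|H|$ is invertible in $\F$, it follows that
\[
\tau_G(f)=\frac1{|H|}\sum_\chi\tau_P(\pi_\chi(f))
\]
for $f=z^{(a,h)}$, and hence for every $f\in\F[G]$. Applying this to $f=\phi_1\cdots\phi_k$ and using \eqref{eq:trace} gives the decomposition. If more than $d$ of the $\phi_l$ lie in $W_\chi$, then $\prod_l\pi_\chi(\phi_l)$ lies in $J^{d+1}$, which is $0$ by Lemma~\ref{lem:nilpotent}.
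\end{proof}

We can now apply the partitioning tool.

\begin{theorem}\label{thm:group}
For every $t\in(0,1)$,
\[
D(G)-1\ \le\ \frac{\ln|H|+d\ln(1/t)}{-\ln\bigl(1-(1-t)/r\bigr)}\ \le\ r\cdot\frac{\ln|H|+d\ln(1/t)}{1-t}.
\]
Moreover, $D(G)-1\le r\bigl(\sqrt d+\sqrt{\ln|H|}\bigr)^2$.
\end{theorem}

\begin{proof}
We may assume that $G$ is nontrivial. Let $k=D(G)-1$, and let $g_l=(a_l,h_l)$, for $1\le l\le k$, be a zero-sum-free sequence. Choose $\zeta_1,\dots,\zeta_k\in\mu_r$ independently and uniformly at random, and set $\phi_l=z^{g_l}-\zeta_l$. By Lemma~\ref{lem:nonzero}, $T_G^{(k)}(\phi_1,\dots,\phi_k)\ne0$ for every outcome.

For each character $\chi$ and each $l$,
\[
\pi_\chi(\phi_l)=\chi(h_l)(z^{a_l}-1)+\bigl(\chi(h_l)-\zeta_l\bigr).
\]
This lies in $J$ when $\zeta_l=\chi(h_l)$. Since $\chi(h_l)\in\mu_r$, that event has probability $1/r$. So Theorem~\ref{thm:partition} applies to the decomposition of Lemma~\ref{lem:split}, with $N=|H|$.
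\end{proof}

\begin{remark}
When $H$ is trivial, Theorem~\ref{thm:group} gives Olson's bound $D(P)\le d+1$. When $P$ is trivial, it gives $D(H)\le r\ln|H|+1$, which is the bound of~\cite{EK69} in a slightly weaker form.
\end{remark}

\section{Applications of the Partitioning Bound}

\subsection{A Linear Bound for Every Modulus}

We first prove our main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A group of exponent $m$ and rank $n$ embeds in $C_m^n$, and a zero-sum-free sequence in a subgroup is zero-sum-free in the whole group. So it suffices to treat $G=C_m^n$. The lower bound is \eqref{eq:lower}.

Let $q=q(m)$ and $r=m/q$. Apply Theorem~\ref{thm:group} with $P=C_q^n$, $H=C_r^n$ and $t=5/16$. Here $d=n(q-1)$, and $\ln|H|=n\ln r<1.03883\,nq$ by \eqref{eq:bigq}. Also $1<\ln(16/5)<1.16316$. Therefore
\begin{align*}
D(G)-1&\le\frac{16}{11}\,r\bigl(1.03883\,nq+(nq-n)\ln(16/5)\bigr)\\
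&<\frac{16}{11}(1.03883+1.16316)\,mn-\frac{16}{11}\,rn\\
&<3.21\,mn-1 .\qedhere
\end{align*}
\end{proof}

\begin{example}
For a specific modulus, the first inequality of Theorem~\ref{thm:group} gives a better constant. Take $m=6$, $P=C_3^n$, $H=C_2^n$ and $t=2/5$. Then
\[
D(C_6^n)-1\le\frac{\ln2+2\ln(5/2)}{\ln(10/7)}\,n<7.09\,n .
\]
The coefficient of $n$ is $5$ in the conjecture, and about $10.75$ in \eqref{eq:old}.
\end{example}

\subsection{Almost Every Modulus, in Every Rank}

Inequality \eqref{eq:bigq} is close to tight only for very special $m$. For all other moduli, the constant tends to $1$.

\begin{theorem}\label{thm:almostall}
For all $m\ge2$ and $n\ge1$, with $q=q(m)$,
\begin{equation}\label{eq:sharp}
D(C_m^n)\le mn\left(1+\sqrt{\frac{\ln(m/q)}{q}}\,\right)^2 .
\end{equation}
Consequently, for each fixed $\eps>0$, the number of $m\le X$ such that $D(C_m^n)>(1+\eps)mn$ for some $n$ is at most $X^{O_\eps(1/\ln\ln X)}$.
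\end{theorem}

\begin{proof}
Let $r=m/q$. By the last part of Theorem~\ref{thm:group},
\[
D(C_m^n)-1\le rn\bigl(\sqrt{q-1}+\sqrt{\ln r}\bigr)^2\le rn\bigl(\sqrt{q}+\sqrt{\ln r}\bigr)^2-rn .
\]
Since $rn\ge1$, this gives \eqref{eq:sharp}.

Define $\delta>0$ by $(1+\delta)^2=1+\eps$. By \eqref{eq:sharp}, every exceptional $m\le X$ has $q(m)<y$, where $y=\lceil\delta^{-2}\ln X\rceil$. So $m$ divides $\operatorname{lcm}(1,\dots,y)$. In this number, each prime up to $\sqrt y$ has exponent at most $\log_2y$, and each larger prime has exponent at most $1$. There are $O(y/\ln y)$ primes up to $y$, so the number of divisors is at most
\[
(1+\log_2y)^{\sqrt y}\cdot2^{O(y/\ln y)}=e^{O(y/\ln y)}=X^{O_\eps(1/\ln\ln X)} .\qedhere
\]
\end{proof}

\subsection{Every Modulus, in Growing Rank}\label{sec:smallrank}

Girard~\cite{Gir18} uses Theorem~\ref{thm:AD} to pass from $C_m^n$ to the subgroup $C_{q(m)}^n$, where Olson's theorem applies. The relative error is about $A(n)/q(m)$, and $q(m)$ can be as small as about $\ln m$. Theorem~\ref{thm:almostall} lets us stop at a much larger subgroup, whose exponent is at least a fixed power of $m$.

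\begin{theorem}\label{thm:smallrank}
If $m\to\infty$ and $1\le n=o(\ln m/\ln\ln m)$, then $D(C_m^n)=(1+o(1))mn$.
\end{theorem}

\begin{proof}
By \eqref{eq:lower}, we only need the upper bound. Fix $\eta\in(0,1)$, and let $q=q(m)$. Let $r$ be the largest divisor of $m/q$ with $\ln r\le\eta q$. Put $m'=qr$, $s=m/m'$ and $D'=D(C_{m'}^n)$. Since $q(m')=q$, inequality \eqref{eq:sharp} gives
\[
D'\le(1+\sqrt\eta)^2m'n .
\]
If $s=1$, this is already a bound on $D(C_m^n)$. Otherwise, $s$ has a prime factor $\ell\le q$. Since $r\ell$ divides $m/q$, the choice of $r$ gives $r\ell>e^{\eta q}$. Together with \eqref{eq:bigq}, this shows that
\[
m'\ge r\ell>e^{\eta q}>m^{\eta/1.04}.
\]

The subgroup $K=sC_m^n$ is isomorphic to $C_{m'}^n$, and the quotient $C_m^n/K$ is isomorphic to $C_s^n$. Consider any sequence of $s(D'+A(n))$ elements of $C_m^n$. By applying Theorem~\ref{thm:AD} in the quotient $D'$ times, we can remove $D'$ disjoint blocks of length $s$, each with sum in $K$. Some nonempty collection of these $D'$ sums adds up to $0$, and the union of the corresponding blocks is a zero-sum subsequence. Hence $D(C_m^n)\le s(D'+A(n))$.

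In both cases,
\[
D(C_m^n)\le(1+\sqrt\eta)^2mn+A(n)\,m^{1-\eta/1.04}.
\]
Our assumption on $n$ gives $\ln A(n)=o(\ln m)$, so the last term is $o(m)$. The theorem follows since $\eta$ was arbitrary.
\end{proof}

\subsection{Congruences, Divisible Subgraphs and Colored Sum-Free Sets}

Theorem~\ref{thm:main} gives the right order of magnitude in several related problems. The first two below are studied in~\cite{BS80} and~\cite{AFK84}, respectively.

\begin{corollary}
Let $m\ge2$, $n\ge1$ and $k\ge3.21\,mn$ be integers.
\begin{enumerate}
\item Every system of $n$ homogeneous linear congruences modulo $m$ in $k$ unknowns has a nonzero solution in $\{0,1\}^k$.
\item Every loopless multigraph with $n$ vertices and $k$ edges has a subgraph with at least one edge in which all degrees are divisible by $m$.
\item Every $k$-colored sum-free set in $C_m^n$ has at most one element.
\end{enumerate}
\end{corollary}

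\begin{proof}
For the first statement, apply Theorem~\ref{thm:main} to the columns of the coefficient matrix. For the second, apply it to the incidence vectors of the edges. The third follows from Lemma~\ref{lem:independent}.
\end{proof}

The first and third statements fail for $k=n(m-1)\ge2$, by \eqref{eq:lower}. The second fails for a tree with each edge repeated $m-1$ times, which has $k=(n-1)(m-1)$.

\begin{remark}
Two gaps remain. When $q(m)=O(\ln m)$ and $n$ is large, we determine $D(C_m^n)$ only up to a constant factor. Also, our tool needs the order $k$ to be comparable to $mn$. It therefore does not improve the bounds on tri-colored sum-free sets in $C_m^n$, whose growth rate was determined for prime powers $m$ in~\cite{KSS18}.
\end{remark}

\end{document}
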